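\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thrm}{Theorem}
\renewcommand{\thethrm}{\Alph{thrm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fT}{\mathfrak T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bM}{\mathbf M}
\newcommand{\bw}{\mathbf w}
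\newcommand{\bx}{\mathbf x}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathrm T}
\newcommand{\Ht}{\mathrm H_{top}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}

\title[A Springer correspondence for symmetric pairs]{Quiver varieties and a Springer correspondence for symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fk$ be the fixed-point subalgebra of the Chevalley involution of a simple Lie algebra of type ADE. We construct its irreducible representations from Li's $\sigma$-quiver varieties. For one of the two possible signs of the bilinear forms, each isotypic part of the top homology of the central fiber, under the component group of the framing, is zero or an irreducible representation of the symmetric subgroup $K$. Every irreducible representation of $K$ arises exactly once. After tensoring with a spin module, the other sign gives the genuine representations of the double cover of $K$. We obtain bases of these representations and a branching rule in terms of irreducible components.
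\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a Dynkin diagram of type ADE, $\g$ its simple Lie algebra and $G$ the simply connected group. By a theorem of Nakajima~\cite{N94,N98}, the top homology of the central fiber $\fL(W)$ of the quiver variety $\M(W)$ is an irreducible $\g$-module, and every finite dimensional irreducible module comes from exactly one framing $W$.

Li~\cite{Li} proposed a parallel theory for a symmetric pair $(\g,\fk)$, in which $\M(W)$ is replaced by the fixed locus $\fS(W)$ of a symplectic involution $\sigma$. He conjectured that $U(\fk)$ maps to the convolution algebra of this $\sigma$-quiver variety. The purpose of this paper is to prove the analogue of Nakajima's theorem itself for the split pairs, in which $\fk$ is generated by the elements $b_i=e_i+f_i$. In types $\mathrm A_\ell$, $\mathrm D_\ell$, $\mathrm E_6$, $\mathrm E_7$, $\mathrm E_8$, the algebra $\fk$ is
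\[
\mathfrak{so}_{\ell+1},\quad \mathfrak{so}_\ell\oplus\mathfrak{so}_\ell,\quad \mathfrak{sp}_8,\quad \mathfrak{sl}_8,\quad \mathfrak{so}_{16}.
\]

For the pairs of type AIII, the $\sigma$-quiver varieties are partial Springer resolutions of Slodowy slices of classical groups~\cite{Li}, and one can work with flag varieties; see~\cite{BKLW,SY}. For the split pairs they are moduli spaces of orthogonal or symplectic instantons on ALE spaces~\cite{N18}. Nakajima~\cite{N25} found that Li's twisted Yangian action requires a compatible polarization. He verified this condition for orthogonal instantons in types A, D and $\mathrm E_6$, disproved it for symplectic instantons in type $\mathrm A_\ell$ with $\ell\ge2$, and identified the twisted Yangians in type A. These works leave open which representations the top homology affords for a split pair. Highest weight arguments are not available here, because $\fk$ meets the Cartan subalgebra trivially and $\fS(W)$ lies in a single weight.

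The involution $\sigma$ depends on a bilinear form on $W$. There are two choices for its sign, which we call orthogonal and symplectic (Definition~\ref{def:sign}). Fix one of them and let $\bw=\dim W$. Let $N_\bw$ be the vector space spanned by the Lagrangian irreducible components of $\fL(W)^\sigma\subset\fS(W)$. The component group $A_\bw$ of the isometry group of $W$ is an elementary abelian $2$-group. It decomposes $N_\bw$ into isotypic parts $N_{\bw,\chi}$.

Let $K\subset G$ be the connected subgroup with Lie algebra $\fk$. Call a finite dimensional $\fk$-module \emph{genuine} if the $b_i$ act semisimply with eigenvalues in $\frac12+\Z$. A \emph{spin module} is a simple module over the algebra with generators $\gamma_i$, where $\gamma_i^2=1$ and two generators anticommute if they are adjacent in $\Gamma$ and commute otherwise.

\begin{thrm}[Theorem~\ref{main}]\label{A}
\begin{enumerate}
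\item For the orthogonal sign, $K$ acts on $N_\bw$ and commutes with $A_\bw$. The nonzero spaces $N_{\bw,\chi}$ are irreducible and pairwise non-isomorphic, and every irreducible representation of $K$ is among them.
\item For the symplectic sign, $\fk$ acts on $N_{\bw,\chi}\otimes\mathbb S$ for each spin module $\mathbb S$. The nonzero modules so obtained are irreducible and pairwise non-isomorphic, and they are exactly the genuine irreducible $\fk$-modules.
\end{enumerate}
\end{thrm}

If $\Gamma\ne\mathrm A_1$, the two parts together give every finite dimensional irreducible $\fk$-module. These are the $K$-types of the split real group and of its double cover. For $\mathrm{SO}(2p+1)$ the groups $A_\bw$ are trivial, and we determine the highest weights in Example~\ref{ex}. We do not describe the set of pairs with $N_{\bw,\chi}\neq0$ in general, and we do not treat the non-split pairs in Li's list.

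\begin{thrm}[Corollaries~\ref{image}, \ref{basis}, Theorem~\ref{branch}]
Take the orthogonal sign.
\begin{enumerate}
\item $U(\fk)$ maps to the convolution algebra of $\fS(W)$, with image isomorphic to $\bigoplus\End N_{\nu,\chi}$. Here $\nu$ runs over the strata of the affine quiver variety that contain a fixed point.
\item The irreducible components give each irreducible $K$-module a basis adapted to the eigenvalue filtrations of all the $b_i^2$.
\item Each multiplicity in the restriction of an irreducible $G$-module to $K$ is a count, without signs, of irreducible components of an attracting set.
\end{enumerate}
\end{thrm}

The proof uses the algebra $\cA$ of Lagrangian correspondences that are given for all $W$ at once and are compatible with transversal slices. Its simple modules are the $N_{\bw,\chi}$. Localization for a torus action lets one tensor these modules with representations of $G$. This refines the coideal structure in~\cite[\S5.3]{Li}. By duality for representations of $G$, the comparison of $\cA$-linear with $\fk$-linear maps then reduces to maps into $N_0=\C$, and these are controlled by a computation in rank one. The use of duality in this way is standard for module categories~\cite{O03}.

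\section{Nakajima varieties and $\sigma$-quiver varieties}

In this section, we fix notation and recall the results that we use.

\subsection{Graph}
Let $I$ and $H$ be the sets of vertices and arrows of $\Gamma$. An arrow $h$ goes from $\mathbf o(h)$ to $\mathbf i(h)$, and $\bar h$ is its opposite. Let $(c_{ij})$ be the Cartan matrix and $P\supset Q$ the weight and root lattices. Let $a$ be the automorphism of $\Gamma$ with $w_0\alpha_i=-\alpha_{a(i)}$. Choose $\ve:H\to\{\pm1\}$ with $\ve(\bar h)=-\ve(h)$ and with $\ve(ah)=\ve(h)$ unless $ah=\bar h$. The exception occurs only for the middle edge of $\mathrm A_{2p}$.

\subsection{Nakajima varieties}
For $I$-graded spaces $V,W$, let $\bM(V,W)$ be the symplectic space of all $\bx=(x_h,p_i,q_i)$ with $x_h:V_{\mathbf o(h)}\to V_{\mathbf i(h)}$, $p_i:W_i\to V_i$ and $q_i:V_i\to W_i$. Let $\Lambda(V,W)$ be the zero level of the moment map of $G_V=\prod\mathrm{GL}(V_i)$, given by $\sum_{\mathbf i(h)=i}\ve(h)x_hx_{\bar h}=p_iq_i$. Put $\bw=\dim W=\sum\dim W_i\,\omega_i$. The \emph{weight} of $\bx$ is $\bw-\sum\dim V_i\,\alpha_i$.

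A point is \emph{stable} if $\ker q$ contains no nonzero $x$-invariant graded subspace, and \emph{costable} if $\im p$ generates $V$. Let $\M^\mu(W)$ be the variety of stable orbits of weight $\mu$ in $\Lambda(V,W)$, and $\M(W)=\bigsqcup_\mu\M^\mu(W)$. Let $\M_0(W)=\Lambda(V,W)/\!/G_V$ for any sufficiently large $V$. Each of its points is represented by $\bx^0\oplus0$ with $\bx^0$ stable and costable. The weight $\nu\le\bw$ of $\bx^0$ is dominant, and it defines a finite stratification by smooth subvarieties $\M_0^\nu(W)$. The stratum with $\nu=\bw$ is the origin.

We use the following facts~\cite{N94,N98,N03,CB01}. Each nonempty $\M^\mu(W)$ is a connected symplectic manifold, and the projective morphism $\pi:\M(W)\to\M_0(W)$ maps it birationally onto its image. The fiber $\fL(W)=\pi^{-1}(0)$ and the fiber product $\M(W)\times_{\M_0(W)}\M(W)$ are Lagrangian. On $\fL(W)$ we have $p=0$, and $x$ is nilpotent.

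\subsection{Lagrangian cycles}\label{cycles}
Let $X$ be a smooth symplectic variety, whose components may have different dimensions. Let $\pi:X\to X_0$ be proper with $X\times_{X_0}X$ isotropic. For an isotropic subvariety $Y$, let $\Ht(Y)$ be the complex vector space spanned by its Lagrangian irreducible components. Then $\cH(X)=\Ht(X\times_{X_0}X)$ is an algebra under convolution, the second factor being the source. It acts on $\Ht(Y)$ when $Y\subset X$ is a closed isotropic union of fibers. Since $\pi$ is semismall, the decomposition theorem shows that the intersection form on $\Ht(\pi^{-1}(x))$ is nondegenerate~\cite[\S8.9]{CG}, \cite{dCM}.

Let $\C_i$ be the one dimensional representation at the vertex $i$. The Hecke correspondence $\fP_i$ consists of the pairs $(z',z)$ in $\M(W)$ such that $z'$ is a subrepresentation of $z$ with quotient $\C_i$. Let $E_i$ and $F_i$ be the classes of $\fP_i$ and of its transpose. On $\M^\mu(W)$ put $h_i=(\mu,\alpha_i)$ and $m_i=(-1)^{h_i}$. With the sign corrections removed, the relations of~\cite{N98,N01,V00} read
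\begin{equation}\label{U}
\begin{gathered}
E_iF_j-F_jE_i=-\delta_{ij}m_ih_i,\qquad E_iE_j=E_jE_i\quad(c_{ij}=0),\\
E_i^2E_j+2E_iE_jE_i+E_jE_i^2=0\quad(c_{ij}=-1),
\end{gathered}
\end{equation}
together with the last two for the $F_i$. They are the relations of the quantum group at $q=-1$. If $\dim U=\lambda$, then $L(\lambda)=\Ht(\fL(U))$ is the simple module of highest weight $\lambda$~\cite{N98}.

\subsection{The involution $\sigma$}
A \emph{sign} is an $a$-invariant function $\delta:I\to\{\pm1\}$ that alternates along each edge not reversed by $a$. There are two signs, $\delta$ and $-\delta$. A \emph{formed space} of sign $\delta$ is an $I$-graded space $W$ with perfect pairings $W_i\times W_{a(i)}\to\C$ such that $\langle u,v\rangle=\delta_i\langle v,u\rangle$. It is determined up to isometry by $\bw$. Let $G_W^\sigma$ be its isometry group, a product of orthogonal, symplectic and general linear groups, and let $A_\bw=\pi_0(G^\sigma_W)$. For any $U$, put $U^\vee_i=U_{a(i)}^*$. The hyperbolic space $\mathbb H(U)=U\oplus U^\vee$ is a formed space of either sign.

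Give $V$ a form of sign $-\delta$ and define adjoints by $\langle fu,v\rangle=\langle u,f^*v\rangle$. Put $s_h=1$ if $ah=\bar h$ and $s_h=\ve(h)$ otherwise. The transpose
\begin{equation}\label{t}
t(x_h,p_i,q_i)=(s_hx_{a\bar h}^*,\,-q_{a(i)}^*,\,p_{a(i)}^*)
\end{equation}
is a symplectic involution of $\bM(V,W)$. It normalizes $G_V$, preserves $\Lambda(V,W)$ and exchanges stable and costable points. Composing with the reflection functor of $w_0$ gives a symplectomorphism
\[
\sigma=S_{w_0}\circ t:\M^\mu(W)\to\M^{-\mu}(W).
\]
This is the map of~\cite[\S4]{Li} for the split pair, up to a rescaling of the pairings in type $\mathrm A_{2p}$. Reflection functors commute with $\pi$ and with direct sums. By birationality, $\sigma$ is the only lift of the involution $t$ of $\M_0(W)$, even locally over $\M_0(W)$. In particular $\sigma^2=1$. We put
\[
\fS(W)=\M(W)^\sigma\subset\M^0(W),\qquad N_\bw=\Ht(\fL(W)^\sigma)=\bigoplus_{\chi}N_{\bw,\chi},
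\]
where $\chi$ runs over the characters of $A_\bw$. Section~\ref{cycles} applies to $X=\fS(W)$.

\section{Symmetric pairs and signs}

In this section, we rewrite the representations of $\fk$ in the form in which the geometry produces them.

\subsection{The category $\cR$}
Let $\cR$ be the category of finite dimensional $P$-graded spaces with operators $E_i,F_i$ of degrees $\pm\alpha_i$ satisfying \eqref{U}. The form $(\,,)$ is alternating on $Q/2Q$. Write $Q/2Q$ as the direct sum of its radical and two isotropic subspaces, and let $\phi$ be the projection onto one of the latter. Then
\begin{equation}\label{phi}
(\phi\alpha,\alpha')+(\alpha,\phi\alpha')\equiv(\alpha,\alpha')\pmod 2.
\end{equation}
Let $n_i$ act in weight $\mu$ by $(-1)^{(\phi\alpha_i,\mu)}$. It is a fixed monomial in the $m_j$. Choose $c_i$ with $c_i^2=(-1)^{(\phi\alpha_i,\alpha_i)}$. By \eqref{phi}, the relations \eqref{U} are equivalent to the Serre relations for
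\[
e_i=c_iE_in_i,\qquad f_i=-c_iF_im_in_i .
\]
So $\cR$ is the category of representations of $G$, and
\[
b_i=c_i\bar B_in_i,\qquad\text{where }\bar B_i=E_i-F_im_i.
\]

We give $\cR$ the tensor product of the quantum group:
\begin{equation}\label{Delta}
\Delta E_i=E_i\otimes m_i+1\otimes E_i,\qquad \Delta F_i=F_i\otimes1+m_i\otimes F_i.
\end{equation}
For $L\in\cR$, let $E_i,F_i,h_i$ act on $L^*$ by the transposes of $-m_iE_i$, $-F_im_i$, $-h_i$. Then $L^*\in\cR$, and the usual maps $\mathrm{ev}:L\otimes L^*\to\C$ and $\mathrm{coev}:\C\to L^*\otimes L$ are morphisms in $\cR$.

\subsection{The categories $\cB_\beta$}
For $\beta\in\{0,\frac12\}$, let $\cB_\beta$ be the category of finite dimensional spaces with semisimple operators $B_i$ such that
\begin{equation}\label{B}
B_iB_j=B_jB_i\ \ (c_{ij}=0),\qquad B_i^2B_j+2B_iB_jB_i+B_jB_i^2=B_j\ \ (c_{ij}=-1).
\end{equation}
We require the eigenvalues to lie in $\Z$ if $\beta=0$, and in $\frac12+2\Z$ if $\beta=\frac12$. The second kind of module is an analogue at $q=-1$ of the nonclassical representations of~\cite{IK}. For spin modules, see~\cite{HKL}.

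\begin{lem}\label{alg}
\begin{enumerate}
\item $\cB_0$ is isomorphic to the category of representations of $K$, in such a way that $b_i^2=B_i^2$.
\item A genuine $\fk$-module is the same as an object of $\cB_{1/2}$ with a commuting action of the $\gamma_i$, by the rule $b_i=B_i\gamma_i$.
\item For $L\in\cR$, the operators $\beta m_i+\bar B_i$ define an object $L_\beta\in\cB_\beta$. Every object of $\cB_\beta$ is a direct summand of some $L_\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\cite{B89}, the defining relations of $\fk$ are $[b_i,b_j]=0$ for $c_{ij}=0$ and $[b_i,[b_i,b_j]]=b_j$ for $c_{ij}=-1$. The group $\pi_1(K)$ is generated by the loop $\exp(2\pi\sqrt{-1}sb_i)$, for any $i$, and has order two unless $\Gamma=\mathrm A_1$. So a $\fk$-module integrates to $K$ exactly when the $b_i$ are semisimple with integer eigenvalues.

(1) On an object of $\cB_0$, put $m_i=\cos\pi B_i$. If $c_{ij}=-1$, then by \eqref{B} the operator $B_j$ takes the eigenvalue $n$ of $B_i$ to $-n\pm1$. Hence $m_iB_j=(-1)^{c_{ij}}B_jm_i$, and the $m_i$ commute. Put $b_i=c_iB_in_i$. Then $b_i^2=B_i^2$ and $\ker b_i=\ker B_i$, so $b_i$ is semisimple with integer eigenvalues. By \eqref{phi}, the relations \eqref{B} become those of $\fk$. Since $m_i=\cos\pi b_i$, the construction can be reversed.

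(2) On a genuine module put $\gamma_i=\sin\pi b_i=-\sqrt{-1}\exp(\pi\sqrt{-1}b_i)$. Conjugation by $\gamma_i$ multiplies both $b_j$ and $\gamma_j$ by $(-1)^{c_{ij}}$. So the operators $B_j=b_j\gamma_j$ commute with the $\gamma_i$. They satisfy \eqref{B} and have eigenvalues in $\frac12+2\Z$. Conversely $\sin(\pi B_i\gamma_i)=\gamma_i$ for such $B_i$.

(3) Both categories are semisimple by (1) and (2). The object $L_0$ is the restriction of $L$ to the reductive subgroup $K$, which settles the case $\beta=0$.

Let $\beta=\frac12$ and let $\mathbb S$ be a spin module, with $b_i=\gamma_i/2$. For $c_{ij}=-1$, the operator $m_i$ commutes with $\bar B_i$ and anticommutes with $\bar B_j$. Writing the second relation in \eqref{B} with anticommutators as $\{B_i,\{B_i,B_j\}\}=B_j$, we see that it passes from the $\frac12m_i$ and the $\bar B_i$ to their sums. The other conditions for $L_\beta\in\cB_\beta$ are clear.

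If $N\in\cB_\beta$ is simple, then $N\otimes\mathbb S\otimes\mathbb S^*$ is a $K$-module. So $N\otimes\mathbb S$ embeds in the $\fk$-module $\mathbb S\otimes L$ for some $G$-module $L$. On the latter, (2) gives
\[
B_i=\tfrac12\otimes m_i+c_i\gamma_i\otimes\bar B_in_im_i .
\]
By \eqref{phi}, the operators $c_i\gamma_i\otimes E_in_im_i$ and $c_i\gamma_i\otimes F_in_im_i$ satisfy \eqref{U}. They make $\mathbb S\otimes L$ an object $L'$ of $\cR$, and $N$ embeds in $L'_\beta$.
\end{proof}

\section{Local structure of $\sigma$-quiver varieties}

In this section, we make Nakajima's local descriptions of quiver varieties~\cite{N01} compatible with $\sigma$. Neighborhoods are taken in the analytic topology.

\subsection{Charts}
Let $x\in\M_0^\nu(W)$ be fixed by $t$, and represent it by a stable and costable $\bx^0\in\Lambda(V^0,W)$. The transpose of $\bx^0$ is isomorphic to $\bx^0$ in exactly one way. This isomorphism is a form of sign $-\delta$ on $V^0$ for which $t\bx^0=\bx^0$. Let $V=V^0\oplus V'$ be an orthogonal sum with $V'$ large. The orbit of $\bx=\bx^0\oplus0$ is closed and has stabilizer $G_{V'}$. Its symplectic slice is $T_x\oplus\bM(V',W_x)$, where $T_x$ is the tangent space of the stratum and $(W_x)_i$ is the middle cohomology of
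\[
V^0_i\to W_i\oplus\textstyle\bigoplus_{\mathbf o(h)=i}V^0_{\mathbf i(h)}\to V^0_i ;
\]
see~\cite{N01,CB03}. We have $\dim W_x=\nu$. The involution $t$ acts on the slice. On $\bM(V',W_x)$ it is given by \eqref{t}, for a form of sign $\delta$ on $W_x$.

Given a symplectic space $T$ with an involution and a formed space $W'$ of sign $\delta$, consider the Hamiltonian model
\[
G_V\times_{G_{V'}}\bigl((\mathrm{Lie}\,G_{V'})^\perp\oplus T\oplus\bM(V',W')\bigr).
\]
Its zero level is $G_V\times_{G_{V'}}(T\times\Lambda(V',W'))$.

\begin{Def}
A \emph{chart} at $x$ is an isomorphism of Hamiltonian $G_V\rtimes\langle t\rangle$-manifolds from a saturated neighborhood of the zero section of such a model onto a saturated neighborhood of $G_V\bx$, taking the base point to $\bx$. It is \emph{normalized} if $T=T_x$, $W'=W_x$ and its differential is the identity on the slice.
\end{Def}

Normalized charts exist by the holomorphic symplectic slice theorem for reductive groups~\cite{Lo06,Ma22}. If a torus in $G^\sigma_W$ fixes $x$, the same theorem gives one that is equivariant for the torus. After a translation of $T$, a chart is also a chart at the nearby fixed points of the stratum. Composing it with a chart at a nearby fixed point of $\M_0(W')$ again gives a chart. Omitting $t$, we obtain the notion of a chart on a Nakajima variety, and the next two lemmas hold for these too.

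\begin{lem}\label{chart}
A chart identifies $\M(W)$ over a neighborhood of $x$ with $T\times\M(W')$ over a neighborhood of the origin. The identification respects weights, Hecke correspondences and $\sigma$. In particular, it identifies $\fS(W)$ locally with $T^t\times\fS(W')$.
\end{lem}

\begin{proof}
If $V'=V^1\oplus V^2$, then $\Lambda(V^0\oplus V^1,W)$ is the fixed locus of $G_{V^2}$. So the chart restricts to all smaller dimension vectors, and the size of $V'$ plays no role. Stability is expressed by limits under one parameter subgroups, by the Hilbert--Mumford criterion. So is the relation $(z',z)\in\fP_i$, which says that $z$ tends to $z'\oplus\C_i$ under a cocharacter acting on one line of $V_i$. Both are therefore preserved. Finally, $\sigma$ is preserved because it is the unique local lift of $t$.
\end{proof}

\begin{lem}\label{unique}
The identifications of $\pi^{-1}(x)^\sigma$ with $\fL(W')^\sigma$ and with $\fL(W'')^\sigma$ given by two charts differ, up to homotopy, by an isometry $W'\to W''$. Two normalized charts give homotopic identifications.
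\end{lem}

\begin{proof}
Let $\psi$ be the transition map between the zero levels of the two models. Conjugate $\psi$ by the dilation of the slices by $s$, and let $s\to0$. This is an equivariant isotopy from $\psi$ to its differential $\psi_0$, and it preserves the fiber over $x$. This proves the second statement.

The map $\psi_0$ restricts to a symplectic $G_{V'}$-isomorphism $\bM(V',W')\to\bM(V',W'')$. By Schur's lemma, it multiplies $x_h$ and $x_{\bar h}$ by inverse scalars and acts on $(p,q)$ through an isomorphism $W'\to W''$. Since $\Gamma$ is a tree, we can write it as $zg$ with $z$ central in $G_{V'}$ and $g:W'\to W''$. It commutes with $t$. Looking at the arrows, we find that $z^{-1}tzt$ is a scalar, and then that $g^*g$ is a scalar. Scalars act trivially on $\M(W')$, so we may rescale $g$ to an isometry.
\end{proof}

\subsection{Reduction to subgraphs}
For $J\subset I$, let $\xi^J$ be the stability parameter equal to $0$ on $J$ and to $1$ elsewhere. Stable points are $\xi^J$-semistable. Let $\pi_J$ send a point of $\M(W)$ to its $\xi^J$-polystable representation, taken up to summands $\C_j$ with $j\in J$. It is a proper map. A subscript $J$ will refer to the graph $J$, with its own automorphism $a_J$ and longest element $w_J$.

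\begin{prop}\label{levi}
The involution $\sigma$ exchanges $\fP_i$ with its transpose. Let $|J|\le2$ and $z\in\fS(W)$. There are a formed space $W'$ for $J$, of some sign on each component of $J$, and a vector space $T$ with an involution, with the following property. A neighborhood of the $\pi_J$-fiber through $z$ is isomorphic to a neighborhood of $0\times\fL_J(W')$ in $T\times\M_J(W')$, compatibly with fibers, with the $\fP_j$ for $j\in J$, and with $\sigma$. If a circle in $G^\sigma_W$ fixes $z$, the isomorphism can be taken equivariant.
\end{prop}

The first statement goes back to the work on Lusztig's opposition in~\cite{N03,VV03}.

\begin{proof}
Put $u=w_Jw_0$ and $\mathbb D=S_u\circ t$, so that $\sigma=S_{w_J}\circ\mathbb D$. The transpose takes the parameter $\xi^J$ to $-a\xi^J$, and $u$ takes it back to $\xi^J$. Along a reduced word for $u$, each reflection is made at a vertex $i$ where the current parameter is negative. On semistable representations, the corresponding functor therefore replaces $V_i$ by the kernel of a surjection onto $V_i$. It is exact, invertible and defined in families. So $\mathbb D$ is a contravariant autoequivalence of the category of $\xi^J$-semistable representations, and it takes $\C_j$ to $\C_{a_J(j)}$.

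Take $J=\{i\}$. If $z'\subset z$ has quotient $\C_i$, then $\mathbb Dz\to\mathbb Dz'$ is onto with kernel $\C_i$. Taking kernels at $i$ once more gives $\sigma z\subset\sigma z'$ with quotient $\C_i$. This is the first statement.

Now apply the slice theorem at the polystable point $\pi_J(z)$, with many summands $\C_j$. As in Lemma~\ref{chart}, we obtain a symplectic local isomorphism with $T\times\M_J(W')$ that has all the required properties except the one concerning $\sigma$. The functor $S_{w_J}$ commutes with $\pi_J$, so by birationality it becomes the reflection functor of the graph $J$.

Apply $\mathbb D$ to the family of representations over $T\times\Lambda_J(V',W')$. Trivialize the resulting vector bundles equivariantly near the origin and project back to the slice. This shows that $\mathbb D$ is induced by an automorphism $\psi$ of the germ of the scheme $T\times\Lambda_J(V',W')$ at the origin, which normalizes $G_{V'}$ in the same way as a transpose for $J$. Put $\psi_s(y)=s^{-1}\psi(sy)$, a holomorphic family with $\psi_0$ linear, and $\sigma_s=S_{w_J}\circ\psi_s$. For $s\ne0$ the map $\sigma_s$ is conjugate to $\sigma$ by a dilation. Hence for every $s$, it is a symplectic involution that preserves $0\times\fL_J(W')$ and transposes the $\fP_j$.

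The vector field $\eta_s=\dot\sigma_s\circ\sigma_s$ satisfies $\sigma_{s*}\eta_s=-\eta_s$. Therefore the flow of $\frac12\eta_s$ conjugates $\sigma_0$ to $\sigma_s$. This flow preserves the compact set $0\times\fL_J(W')$, so it exists nearby for $0\le s\le1$. It preserves the fibers and the $\fP_j$, because the maps $\sigma_s\sigma_{s'}$ do, and it commutes with the circle. So we may replace $\sigma$ by $\sigma_0$.

The linear map $\psi_0$ preserves $T$, and it preserves the moment map equations on $\bM_J(V',W')$. Apply Schur's lemma on each component of $J$. Up to the center of $G_{V'}$, the map $\psi_0$ is there a scalar multiple of \eqref{t}, for some perfect pairings on $W'$. As $\sigma_0$ is symplectic, the scalar can be absorbed into $G_{V'}\times G_{W'}$. The square $\sigma_0^2=1$ is induced by the element of $G_{W'}$ that measures the failure of the pairings to have a given sign. Only scalars in $G_{W'}$ act trivially in types $\mathrm A_1$ and $\mathrm A_2$. Transposing the pairings twice shows that this scalar is $\pm1$. So $W'$ is a formed space.
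\end{proof}

\subsection{The two signs}
For $z\in\fS(W)$, let $k_i(z)$ be the multiplicity of $\C_i$ in the top of $z$. Take $J=\{i\}$ above. The $\pi_J$-fiber through $z$ consists of all subspaces of $W'=\C^{2k}$, where $k=k_i(z)$. The involution $\sigma$ acts on it by taking orthogonal complements for a symmetric or skew form. By~\cite[Theorem 6.2.1]{Li}, $\fS(W)$ is locally
\begin{equation}\label{rankone}
T^t\times T^*\cG,\qquad\cG=\{\text{maximal isotropic subspaces of }\C^{2k}\}.
\end{equation}

\begin{lem}
For one of the two signs, these forms are symmetric for all $W$, $z$ and $i$. For the other sign, they are all skew.
\end{lem}

\begin{proof}
Let $z\in\fS(W)$ and $z'\in\fS(W')$, where $W$ and $W'$ have the same sign. The form attached to $z\oplus z'$ restricts to those attached to $z$ and $z'$. So the type of a nonzero form depends only on $i$ and on the sign.

The involutions of $\M(\mathbb H(U))$ for the two signs differ by $g=\mathrm{id}_U\oplus(-\mathrm{id}_{U^\vee})$. Both fix the points $z\oplus\sigma z$ with $z\in\M(U)$. At such a point, $\C^{2k}$ is the sum of two isotropic subspaces on which $g$ acts by $1$ and $-1$. So changing the sign changes the type.

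Finally, let $\bw$ be the highest root. Then $W$ has a form of at least one sign. The variety $\M^0(W)$ is the minimal resolution of a Kleinian singularity, and its exceptional curve $C_i$ is the only nontrivial $\pi_{\{i\}}$-fiber. The form at $i$ is skew exactly when $\sigma$ fixes $C_i$ pointwise. The fixed locus is a symplectic submanifold of a connected surface, so this happens exactly when $\sigma$ is the identity. Hence the type does not depend on $i$.
\end{proof}

\begin{Def}\label{def:sign}
The first sign is called \emph{orthogonal}, and for it we put $\beta=0$. The second is called \emph{symplectic}, and for it we put $\beta=\frac12$.
\end{Def}

From now on a sign is fixed.

\section{Stable operators and the coideal structure}

In this section, we construct an algebra whose simple modules are the $N_{\bw,\chi}$, and we tensor its modules with objects of $\cR$.

\subsection{Stable operators}
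\begin{Def}
A \emph{stable operator} is a family $h=(h_W)$ with $h_W\in\cH(\fS(W))$, indexed by all formed spaces, such that every chart identifies $h_W$ with $1\otimes h_{W'}$. Let $\cA$ be the algebra of stable operators. Let $\cU$ be the algebra defined in the same way for Nakajima varieties.
\end{Def}

\begin{prop}\label{stable}
The action on central fibers gives isomorphisms
\[
\cA\cong\prod_\bw\End_{A_\bw}(N_\bw),\qquad\cU\cong\prod_\lambda\End L(\lambda).
\]
We have $h_W=0$ if and only if $h$ kills $N_\nu$ for every $\nu$ with $\M_0^\nu(W)^t\ne\emptyset$.
\end{prop}

\begin{proof}
In a chart at $x\in\M_0^\nu(W)^t$, the part of the fiber product lying over the stratum is $T^t\times\fL(W')^\sigma\times\fL(W')^\sigma$. So the components of a Lagrangian cycle that lie generically over this stratum define a \emph{coefficient} in $N_\nu\otimes N_\nu$. A cycle is determined by its coefficients at all $x$.

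For a stable operator, this coefficient is the coefficient $c_\nu$ of $h_{W'}$ at the origin. It is $A_\nu$-invariant, since isometries are charts at the origin. Conversely, let invariant tensors $c_\nu$ be given for all $\nu$. By Lemma~\ref{unique} they define a cycle $h_W$ for each $W$, and these cycles form a stable operator because charts compose. Thus $\cA=\prod_\nu(N_\nu\otimes N_\nu)^{A_\nu}$ as a vector space.

The intersection form is nondegenerate, so convolution identifies $N_\bw\otimes N_\bw$ with $\End N_\bw$. The action of $h$ on $N_\bw$ is $c_\bw$ plus terms depending on finitely many $c_\nu$, namely those with $\nu<\bw$ and $\M_0^\nu(W)^t\neq\emptyset$. Both statements about $\cA$ follow from this triangularity. The proof for $\cU$ is the same, as $G_U$ is connected.
\end{proof}

Let $\cC$ be the category of $\cA$-modules that are finite direct sums of the $N_{\bw,\chi}$. It is semisimple, and the nonzero $N_{\bw,\chi}$ are its distinct simple objects. The algebra $\cU$ contains $E_i,F_i,h_i$, and the corresponding category for $\cU$ is $\cR$.

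\subsection{Residues}\label{res}
In the setting of Section~\ref{cycles}, let a torus $\T$ act on $X\to X_0$ and preserve the symplectic form. A generic cocharacter splits the normal bundle of $X^\T$ as $\mathcal N^+\oplus\mathcal N^-$. In localized equivariant homology, $h\in\cH(X)$ is the direct image of a unique class $h'$ on the fixed locus. The map
\[
\mathrm{loc}(h)=\bigl(e(\mathcal N^+)\boxtimes e(\mathcal N^-)\bigr)\cap h'
\]
is multiplicative by the excess intersection formula. By~\cite[\S3.4]{MO}, $\mathrm{loc}(h)$ is a Lagrangian cycle $\jmath(h)$ with constant coefficients, the \emph{residue} of $h$, plus classes of smaller dimension. It has the following properties.

(a) The map $\jmath:\cH(X)\to\cH(X^\T)$ is an algebra homomorphism. It is local over $X_0$ and compatible with products.

(b) It can be computed in stages, first for a subtorus and then for the quotient, provided that the resulting $\mathcal N^+$ is the same. Indeed, this amounts to taking limits of the coefficients, which are constant.

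(c) If $\jmath(h)=0$, then $\mathrm{loc}(h)$ is nilpotent. So a power of $h$ is a torsion class in equivariant homology.

(d) Suppose that near a fixed point, $Y\subset T^*\cG\times T^*\cG'$ is the conormal bundle of a submanifold $O\subset\cG\times\cG'$ that is submersive over both factors. Then $Y^\T$ occurs in $\jmath[Y]$ with coefficient $(-1)^{r^++r^-}$. Here $r^+$ counts the positive weights along the fiber of $O\to\cG$, and $r^-$ the negative weights along the fiber of $O\to\cG'$.

To see (d), note that the nonzero tangent weights of $Y$ agree up to sign with those of $\mathcal N^+\boxplus\mathcal N^-$. Let superscripts $\pm$ count positive and negative tangent weights. The exponent of $-1$ is
\[
(\cG'^++\cG'^-)-(O^-+\cG^++\cG'^+-O^+)=r^+-r^-.
\]

\subsection{Coideal structure}
Let $W=W'\oplus\mathbb H(U)$, and let $\C^\times$ act on $W',U,U^\vee$ with weights $0,1,-1$. The fixed locus in $\M(W)$ is $\M(W')\times\M(U)\times\M(U^\vee)$, and $\sigma$ exchanges the last two factors. So $\fS(W)^{\C^\times}=\fS(W')\times\M(U)$, as in~\cite[\S5.2]{Li}. Similarly, let $\C^\times$ act on $U_1\oplus U_2$ with weights $0,1$. Residues give homomorphisms
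\begin{align*}
\jmath&:\cH(\fS(W))\to\cH(\fS(W'))\otimes\cH(\M(U)),\\
\Delta&:\cH(\M(U_1\oplus U_2))\to\cH(\M(U_1))\otimes\cH(\M(U_2)).
\end{align*}
They are versions of the maps in~\cite[\S5.3]{Li} and~\cite{N13}. Put
\[
\cA\,\widehat\otimes\,\cU=\prod_{\nu,\lambda}\End_{A_\nu}(N_\nu)\otimes\End L(\lambda).
\]

\begin{prop}\label{coideal}
The maps $\jmath$, for all $W'$ and $U$, are induced by one homomorphism $\cA\to\cA\,\widehat\otimes\,\cU$. Likewise the maps $\Delta$ are induced by one homomorphism $\cU\to\cU\,\widehat\otimes\,\cU$. They define tensor products $\cC\times\cR\to\cC$ and $\cR\times\cR\to\cR$ such that
\[
N\otimes L(0)=N,\qquad(N\otimes L_1)\otimes L_2=N\otimes(L_1\otimes L_2).
\]
\end{prop}

\begin{proof}
Let $h\in\cA$, $x'\in\M_0(W')^t$ and $y\in\M_0(U)$. Take a normalized $\C^\times$-equivariant chart at $x=x'\oplus y\oplus ty$. We have $W_x=W'_{x'}\oplus\mathbb H(U_y)$. By (a), the chart identifies $\jmath(h_W)$ with $1\otimes\jmath(h_{W_x})$.

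Lift $\C^\times$ to $G_V$ so that it has three large weight spaces $V_0,V_+,V_-$. The chart restricts to a normalized chart on
\[
\bM(V_0,W')\times\bM(V_+,U)\times\bM(V_-,U^\vee).
\]
By the isotopy in the proof of Lemma~\ref{unique}, it induces the same map on the homology of the fiber as a product of normalized charts. So the coefficient of $\jmath(h_W)$ at $(x',y)$, read in product charts, is the coefficient of $\jmath(h_{W_x})$ at the origin. The latter depends only on $\nu=\dim W'_{x'}$ and $\lambda=\dim U_y$, and it is $A_\nu$-invariant. As in Proposition~\ref{stable}, these coefficients define an element of $\cA\,\widehat\otimes\,\cU$ that induces every $\jmath(h_W)$. The argument for $\Delta$ is the same.

The algebra $\cA$ acts on $N_{\bw'}\otimes L(\dim U)$ through $\cH(\fS(W))$. By Proposition~\ref{stable}, this module lies in $\cC$. The first equality is the case $U=0$. For the second, let a two dimensional torus act on $W'\oplus\mathbb H(U_1)\oplus\mathbb H(U_2)$ with weight $a_j$ on $U_j$. By (b), both $(\jmath\otimes1)\jmath$ and $(1\otimes\Delta)\jmath$ are the residue for the chamber $a_2>a_1>0$.
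\end{proof}

\section{Hecke correspondences on $\sigma$-quiver varieties}

In this section, we construct stable operators $B_i$ that make each object of $\cC$ an object of $\cB_\beta$.

\subsection{The operators $B_i$}
Let $\fB_i\subset\fS(W)\times\fS(W)$ be the closure of the set of pairs $z\ne z'$ for which there is $z''\in\M(W)$ with $(z'',z),(z'',z')\in\fP_i$. Consider the model \eqref{rankone}, and let $O$ be the set of pairs $(D,D')\in\cG\times\cG$ with $\dim D\cap D'=k-1$. Then $\fB_i$ is the diagonal of $T^t$ times the closure of the conormal bundle of $O$. In particular, it is Lagrangian. Put
\[
B_i=[\fB_i]+\beta.
\]
This is a stable operator by Lemma~\ref{chart}. It acts on $N_0=\C$ by $\beta$.

\begin{prop}\label{jB}
The map $\Delta$ satisfies \eqref{Delta}, and
\begin{equation}\label{coB}
\jmath(B_i)=B_i\otimes m_i+1\otimes\bar B_i.
\end{equation}
For $\Gamma=\mathrm A_1$, the operator $B$ acts on $N_{2k}$ by $(-1)^k(k+\frac12)$ in the symplectic case, and $B^2$ acts by $k^2$ in the orthogonal case.
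\end{prop}

\begin{proof}
By Proposition~\ref{levi} and its analogue without $\sigma$, we may assume that $\Gamma=\mathrm A_1$. Then $m=(-1)^{\dim U}$ on $\M(U)$. We use Section~\ref{res}(d).

The Hecke correspondence is conormal to the variety of pairs $D''\subset D\subset U_1\oplus U_2$ with $\ell=D/D''$ a line. The fibers of the two projections have tangent spaces $\Hom(\ell,(U_1\oplus U_2)/D)$ and $\Hom(D'',\ell)$. According as $\ell$ has weight $0$ or $1$, we find $r^++r^-=\dim U_2$ or $0$ for $E$, and $r^++r^-=0$ or $\dim U_1$ for $F$. This is \eqref{Delta}.

In the orthogonal case, $O$ is closed. For $(D,D')\in O$, put $D''=D\cap D'$ and $\ell=D/D''$, so that $D'/D''=\ell^*$. The fibers of the two projections are projective spaces, with tangent spaces $\Hom(D'',\ell)$ and $\Hom(D'',\ell^*)$. The fixed components are as follows.
\[
\begin{array}{c|ccc}
\text{weight of }\ell&0&-1&1\\ \hline
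\text{component}&B\otimes1&1\otimes E&1\otimes F\\
r^++r^-&\dim U&0&\dim U-1+\dim W'
\end{array}
\]
As $\dim W'$ is even, this gives \eqref{coB}. For $k\ge1$, the space $N_{2k}$ is spanned by the two components $\cG^\pm$ of $\cG$. The excess bundle in $B[\cG^\pm]$ is the cotangent bundle of the fiber $\mathbb P^{k-1}$. So $B[\cG^\pm]=(-1)^{k-1}k[\cG^\mp]$.

In the symplectic case, let $\dim W=2k$. We first compute the residue $\jmath_\T$ for a maximal torus with weights $\pm a_r$, in the chamber $0<a_1<\dots<a_k$. It takes values in $\End(L(1)^{\otimes k})$. For two fixed subspaces that differ in the $r$-th line, (d) gives the entry $(-1)^{k-r}$. For the diagonal entries we use the resolution of $\fB$ by quadruples $(D'',D,D',\xi)$, where $D''\subset D\cap D'$ has dimension $k-1$ and $\xi\in S^2D''$. If $D$ has weights $x_1,\dots,x_k$, localization on the resolution gives the entry
\[
\sum_r\frac{2x_r\prod_{s\ne r}(x_r+x_s)}{-2x_r\prod_{s\ne r}(x_r-x_s)}=\frac{(-1)^k-1}2 .
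\]
The equality is the residue theorem for $\frac1{2u}\prod_s\frac{u+x_s}{u-x_s}$. Since $m=-1$ on $L(1)$, we conclude that $\jmath_\T(B)$ is the operator $\frac12m+\bar B$ on $L(1)^{\otimes k}$.

This operator has the $k+1$ distinct eigenvalues $(-1)^j(j+\frac12)$ with $0\le j\le k$. There are $k+1$ orbits on $\cG\times\cG$, so $\jmath_\T$ is injective on $\cH(\fS(W))$. By Proposition~\ref{stable}, the eigenvalues are those of $B$ on $N_0,N_2,\dots,N_{2k}$. Induction on $k$ gives the eigenvalue on $N_{2k}$.

The residue for a maximal torus is injective on $\cH(\M(U))$ too. Indeed, if $n=\dim U$, this algebra and the image of $U(\mathfrak{sl}_2)$ in $\End(L(1)^{\otimes n})$ both have dimension $\binom{n+3}3$. By (b) and \eqref{Delta}, the two sides of \eqref{coB} have the same residue for a maximal torus. Hence they are equal.
\end{proof}

\subsection{Relations}
\begin{prop}\label{rel}
The operators $B_i$ make each $N_\bw$ an object of $\cB_\beta$.
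\end{prop}

\begin{proof}
A polynomial in the $B_j$ with $j\in J$ is a cycle on the fiber product over $\pi_J$, and it can be computed locally over the target of $\pi_J$. So by Proposition~\ref{levi}, an identity involving at most two indices can be checked on the graph $J$. The sign for $J$ has the same type as the given one, because the forms in \eqref{rankone} are the same.

For $J=\mathrm A_1$, Propositions~\ref{stable} and~\ref{jB} show that on each $\fS_J(W')$, the cycle $B$ is annihilated by a polynomial with simple roots in $\Z$, respectively in $\frac12+2\Z$. For $J=\mathrm A_1\times\mathrm A_1$, the model is a product, and the two operators commute.

It remains to treat $\Gamma=\mathrm A_2$. Here $a$ has no fixed vertex, so every formed space is hyperbolic, say $W=\mathbb H(U)$. Let $\mathcal I\subset\cA$ be the ideal of all $h$ with $\jmath(h_W)=0$. We have $\jmath(B_i)=\beta m_i+\bar B_i$. By Lemma~\ref{alg}(3), the relations \eqref{B} hold modulo $\mathcal I$.

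Let $h\in\mathcal I$. By Section~\ref{res}(c), some power $h_W^n$ is torsion. For Lagrangian components $C,C'$ of $\fL(W)^\sigma$, the intersection number of $h^n[C]$ with $[C']$ can be computed equivariantly, so it vanishes. The intersection form is nondegenerate, and therefore $h$ is nilpotent on $N_\bw$. The image of $\cA$ in $\End N_\bw$ is semisimple and has no nonzero nil ideal. Hence $\mathcal I$ kills $N_\bw$, and \eqref{B} holds on every $N_\bw$. By Proposition~\ref{stable}, it holds in $\cA$.
\end{proof}

\subsection{The eigenvalue filtration}
For a Lagrangian component $C$ of $\fL(W)^\sigma$, let $k_i(C)$ be the generic value of $k_i$ on $C$. Let $\mathcal F_i^k\subset N_\bw$ be the span of the $[C]$ with $k_i(C)\ge k$.

\begin{prop}\label{filt}
The space $\mathcal F_i^k$ is the sum of the eigenspaces of $B_i^2$ with eigenvalue at least $(k+\beta)^2$. If $\bw\ne0$, then $N_\bw=\sum_i\im(B_i-\beta)$.
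\end{prop}

\begin{proof}
The function $k_i$ is upper semicontinuous on $\fS(W)$ and constant on the $\pi_{\{i\}}$-fibers. So $B_i$ preserves $\mathcal F_i^k$. Let $k_i(C)=k$. In the model \eqref{rankone}, the locus $k_i\ge k$ is $T^t\times\cG$. The central fiber is a union of $\pi_{\{i\}}$-fibers. Hence $[C]$ is locally a sum of cycles $[Z]\times[\cG^\circ]$, with $Z\subset T^t$ and $\cG^\circ$ a component of $\cG$. By Proposition~\ref{jB},
\[
B_i^2[C]\equiv(k+\beta)^2[C]\pmod{\mathcal F_i^{k+1}}.
\]
This proves the first statement. Since $-\frac12$ is never an eigenvalue, it follows that $\mathcal F_i^1=\im(B_i-\beta)$.

If $\bw\ne0$, a point of $\fL(W)$ of weight zero has $V\ne0$, $p=0$ and $x$ nilpotent. So it has a quotient $\C_i$ for some $i$. Thus every $[C]$ lies in some $\mathcal F_i^1$.
\end{proof}

\section{The Springer correspondence}

\subsection{The main theorem}
\begin{thm}\label{main}
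Restriction to the operators $B_i$ is an equivalence of categories $\cC\to\cB_\beta$. Consequently Theorem~\ref{A} holds.
\end{thm}

\begin{proof}
Call a linear map between objects of $\cC$ a $B$-map if it commutes with all the $B_i$. We show in three steps that every $B$-map is $\cA$-linear.

First let $\psi:N\to N_0$ be a $B$-map. It kills the image of each $B_i-\beta$. By Proposition~\ref{filt}, it kills every simple summand of $N$ that is not isomorphic to $N_0$. So $\psi$ is $\cA$-linear.

Next let $\varphi:N\to N_0\otimes L$ be a $B$-map, with $L\in\cR$. By \eqref{coB}, the map $\varphi\otimes1$ on $N\otimes L^*$ is a $B$-map. Hence so is
\[
\psi=(1\otimes\mathrm{ev})\circ(\varphi\otimes1):N\otimes L^*\to N_0 .
\]
By the first step, $\psi$ is $\cA$-linear. But $\varphi$ is the composite
\[
N\xrightarrow{\,1\otimes\mathrm{coev}\,}N\otimes(L^*\otimes L)=(N\otimes L^*)\otimes L\xrightarrow{\,\psi\otimes1\,}N_0\otimes L,
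\]
and each of these maps is $\cA$-linear by Proposition~\ref{coideal}.

Finally let $\varphi:N\to N'$ be any $B$-map. By \eqref{coB}, the restriction of $N_0\otimes L$ is $L_\beta$. By Proposition~\ref{rel} and Lemma~\ref{alg}(3), there is an injective $B$-map $\iota:N'\to N_0\otimes L$ for some $L$. Both $\iota$ and $\iota\varphi$ are $\cA$-linear by the second step. So $\varphi$ is $\cA$-linear.

Thus the functor is fully faithful. Every object of $\cB_\beta$ is the image of an idempotent of some $L_\beta$, and this idempotent is an endomorphism of $N_0\otimes L$ in $\cC$. So the functor is an equivalence.

The nonzero $N_{\bw,\chi}$ are therefore exactly the simple objects of $\cB_\beta$, each occurring once. Theorem~\ref{A} now follows from Lemma~\ref{alg}(1) and (2).
\end{proof}

In the rest of the paper the sign is orthogonal. By Proposition~\ref{stable}, the formula $b_i=c_iB_in_i$, with $m_j=\cos\pi B_j$, defines a homomorphism $U(\fk)\to\cA$. Theorem~\ref{main} and the density theorem give the following.

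\begin{cor}\label{image}
The image of $U(\fk)\to\cH(\fS(W))$ consists of the cycles that extend to stable operators. It is isomorphic to $\bigoplus\End N_{\nu,\chi}$, where the sum is over all $\chi$ and all $\nu$ with $\M_0^\nu(W)^t\ne\emptyset$.
\end{cor}

The group $A_\bw$ permutes the Lagrangian components and preserves each $k_i$. So Proposition~\ref{filt} gives the following.

\begin{cor}\label{basis}
Let $C$ run over representatives of the $A_\bw$-orbits of Lagrangian components whose stabilizers lie in $\ker\chi$. The vectors $\sum_{g\in A_\bw}\chi(g)[gC]$ form a basis of the irreducible module $N_{\bw,\chi}$. For each $i$ and $k$, those with $k_i(C)\ge k$ span the sum of the eigenspaces of $b_i^2$ with eigenvalue at least $k^2$.
\end{cor}

\subsection{Branching}
Let $W=\mathbb H(U)$ with $\dim U=\lambda$, and let
\[
\fT_0=\{x\in\M_0(W)^t\mid\lim_{s\to0}s\cdot x=0\}
\]
be the attracting set of the origin for the action of $\C^\times$ above. The sets $\pi_0\,\mathrm{Isom}(W',W_x)$, for a fixed $W'$ of dimension $\nu$, form an $A_\nu$-torsor over $\M_0^\nu(W)^t$. So each character $\chi$ of $A_\nu$ defines a local system of rank one there.

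\begin{thm}\label{branch}
Let $N_{\nu,\chi}\ne0$. Its multiplicity in $L(\lambda)|_K$ is the number of irreducible components of $\fT_0\cap\M_0^\nu(W)$ that are Lagrangian in $\M_0^\nu(W)^t$ and on which the local system $\chi$ is generically trivial.
\end{thm}

\begin{proof}
Let $\fT=\pi^{-1}(\fT_0)\cap\fS(W)$. Since $\pi$ is proper, $\fT$ is the attracting set of $\fL(U)\subset\fS(W)^{\C^\times}$. It is a union of affine bundles over the weight components of $\fL(U)$. So it is Lagrangian, and its irreducible components correspond to those of $\fL(U)$.

Localize a cycle on $\fT$, multiply by $e(\mathcal N^+)$ and take the part of top dimension. As in Section~\ref{res}, this gives a map $\Ht(\fT)\to\Ht(\fL(U))$ that intertwines $h_W$ with $\jmath(h_W)$. It is triangular for the attraction order, with entries $\pm1$ on the diagonal. Hence $\Ht(\fT)\cong N_0\otimes L(\lambda)=L(\lambda)|_K$.

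Filter $\Ht(\fT)$ by the strata over which cycles are supported. This is a filtration by $\cA$-submodules. The quotient for $\nu$ is a direct sum over the Lagrangian components $Z$ of $\fT_0\cap\M_0^\nu(W)$. In a chart at a general point of $Z$, a cycle in the summand for $Z$ has the form $[Z]\times v$ with $v\in N_\nu$, and $\cA$ acts on $v$. The only condition on $v$ is invariance under the monodromy along $Z$. By Lemma~\ref{unique}, this is the monodromy of the torsor. So the summand is the sum of the $N_{\nu,\chi}$ for which $\chi$ is generically trivial on $Z$.
\end{proof}

\begin{example}\label{ex}
Let $\Gamma=\mathrm A_{2p}$, so that $K=\mathrm{SO}(2p+1)$ and all the groups $A_\bw$ are trivial. Each $\bw$ is uniquely of the form $\lambda+a\lambda$, where $\lambda$ is a partition with at most $p$ parts. We claim that $N_\bw$ is the irreducible module $[\lambda]$ of highest weight $\lambda$.

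The module $[\lambda]$ occurs in $L(\lambda)|_K$. By Theorem~\ref{branch}, it is $N_\nu$ for some $\nu\le\bw$. By induction, the modules $N_\nu$ with $\nu<\bw$ have other highest weights. Hence $\nu=\bw$.

Thus $[\lambda]$ has a basis consisting of the Lagrangian components of $\fL(W)^\sigma$, where $\dim W_i=\dim W_{2p+1-i}=\lambda_i-\lambda_{i+1}$ for $i\le p$. For $\lambda=(1)$, these are the $2p+1$ fixed points of $\sigma$ on the minimal resolution of the singularity of type $\mathrm A_{2p}$.
\end{example}

\end{document}
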